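\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{case}{Case}[theorem]
\renewcommand{\thecase}{\arabic{case}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tTh}{\widetilde{\Theta}}
\newcommand{\Sc}{C_c^\infty}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fr}{\mathfrak{r}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
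\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}

\title{Arthur's local classification over positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For quasi-split classical groups over $p$-adic fields, Arthur and Mok constructed the local Langlands correspondence and the Arthur packets, and characterized them by endoscopic character identities.
We prove the same theorem over every local field of odd characteristic, and for unitary groups over characteristic $2$ as well.
\end{abstract}
\maketitle

\section{Introduction}
Fix a local field $\FF$ of characteristic $p>0$, and let $G$ be one of the quasi-split groups $Sp_{2n}$, $SO_{2n+1}$, $SO_{2n}$, $U_n$ over $\FF$. Unless $G$ is unitary, assume that $p\neq 2$. Our result, whose precise form is Theorem \ref{precise}, is this:
\begin{theorem}\label{goal}
The local Langlands correspondence and the Arthur packets exist for $G$. They are characterized by the same twisted and ordinary endoscopic character identities as over characteristic zero.
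\end{theorem}
Over $p$-adic fields this is due to Arthur \cite{Ar} and Mok \cite{Mok}. The closest earlier result over $\FF$ is that of Ganapathy and Varma \cite{GV}, who obtained the correspondence for split $G$ when $p$ is large compared with the rank. The group $GSp_4$ is treated for odd $p$ in \cite{Ga}. Maps from representations to parameters, or to their semisimplifications, are constructed in \cite{GaLo}, \cite{GL} and \cite{FS}. Ordinary endoscopic transfer of functions is proved in \cite{GH} for $p$ above an ineffective bound. Theorem \ref{goal} removes from \cite{GV} both the dependence of $p$ on the rank and the splitness. To our knowledge the character identities and the non-tempered packets are new over $\FF$ even for large $p$. We do not treat symplectic and orthogonal groups over characteristic $2$.

Let $\EE$ be the separable quadratic extension defining $G$ if $G$ is unitary, and let $\EE=\FF$ otherwise. We allow the split torus $SO_2$ only as a factor of a Levi subgroup. A \emph{parameter} $\psi$ of $G$ is an $N$-dimensional representation of $W_\EE\times SL_2(\CC)\times SL_2(\CC)$, bounded on $W_\EE$, of the following type:
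\begin{itemize}
\item orthogonal of determinant $1$, with $N=2n+1$, for $Sp_{2n}$;
\item symplectic, with $N=2n$, for $SO_{2n+1}$;
\item orthogonal with determinant the discriminant character, and $N=2n$, for $SO_{2n}$;
\item conjugate self-dual of sign $(-1)^{n-1}$, with $N=n$, for $U_n$.
\end{itemize}
Let $C_\psi$ be its centralizer in $\widehat G$, let $\cS_\psi=\pi_0(C_\psi/Z(\widehat G)^{W_\FF})$, and let $s_\psi=\psi(1,1,-1)$. The parameter is \emph{tempered} if it is trivial on the second $SL_2$, and \emph{discrete} if in addition $C_\psi$ is finite.

Fix pinnings and an additive character $\psi_\FF$, and hence Whittaker data. Let $\theta$ be the pinned involution of $GL_N(\EE)$ which takes representations to their conjugate duals, and let $\tG=GL_N(\EE)\rtimes\theta$. By \cite{LRS}, $\psi$ gives an irreducible representation $\Pi_\psi$ of $GL_N(\EE)$. Denote by $\tTh_\psi$ its Whittaker-normalized twisted character \cite[\S 2.2]{Ar}.

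If $G=SO_{2n}$ let $w$ be conjugation by a reflection, and otherwise let $w=1$. As in \cite{Ar}, irreducible representations of $G$ are taken up to $w$, and $\Theta_\pi$ is the average of the characters of $\pi$ and $\pi\circ w$. A function on a product of such groups is \emph{symmetric} if it is invariant under the $w$ of each factor. All functions on $\tG$ count as symmetric.

An \emph{endoscopic pair} $(X,H)$ is either $(\tG,G)$, or $(G,H)$ with $H=H'\times H''$ an elliptic endoscopic group. A function $f^H\in\Sc(H)$ is a \emph{transfer} of $f\in\Sc(X)$ if
$$SO(y,f^H)=\sum_x\Delta(y,x)\,O(x,f)$$
for all strongly $X$-regular $y$. Here $O$ and $SO$ are orbital and stable orbital integrals, and $\Delta$ is the Whittaker-normalized factor of \cite{LS}, \cite{KS}. Its definition carries over to $\FF$, see \cite{Di} and Lemma \ref{regular}. A distribution is \emph{stable} if it kills every function whose strongly regular stable orbital integrals vanish.

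\begin{theorem}\label{precise}
\begin{enumerate}
\item For each endoscopic pair $(X,H)$, every symmetric $f\in\Sc(X)$ has a symmetric transfer. Every symmetric function in $\Sc(G)$ is a transfer from $\tG$.
\item There is a unique way to attach to all $G$, $\psi$ and characters $\rho$ of $\cS_\psi$ a finite, possibly empty, sum $\pi(\psi,\rho)$ of irreducible unitary representations of $G$, so that
$$\Theta_{\psi,s}:=\sum_\rho\rho(s_\psi s)\,\Theta_{\pi(\psi,\rho)},\qquad S_\psi:=\Theta_{\psi,1}$$
have the following properties.
\begin{enumerate}
\item $S_\psi$ is stable, and $\tTh_\psi(f)=S_\psi(f^G)$ for $f\in\Sc(\tG)$ and any transfer $f^G$.
\item Suppose that $s\in C_\psi$ satisfies $s^2=1$ and defines an elliptic endoscopic group $H'\times H''$, with parameter $(\psi',\psi'')$. Then $\Theta_{\psi,s}(f)=(S_{\psi'}\otimes S_{\psi''})(f^H)$ for symmetric $f\in\Sc(G)$ and any transfer $f^H$.
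\end{enumerate}
\item On tempered parameters, $(\phi,\rho)\mapsto\pi(\phi,\rho)$ is a bijection onto the irreducible tempered representations, and discrete parameters give the discrete series. If $\phi=\tau\oplus\phi^-\oplus\tau^*$, where $\tau$ is a tempered parameter of some $GL_a(\EE)$ and $\tau^*$ is its conjugate dual, then
\begin{equation}\label{induced}
\Ind\big(\Pi_\tau\otimes\pi(\phi^-,\rho^-)\big)=\bigoplus_{\rho|_{\cS_{\phi^-}}=\rho^-}\pi(\phi,\rho).
\end{equation}
\end{enumerate}
\end{theorem}

We approximate $\FF$ by $p$-adic fields of growing ramification. Two things could go wrong in the limit. The members of a packet could acquire unbounded level while the parameter stays fixed, or the parameter of a fixed representation could acquire unbounded depth. We exclude both by means of the following theorem:
\begin{theorem}\label{main}
Let $X$ be $\tG$, $G$ or $GL_a(\EE)$, and let $f\in\Sc(X)$ have vanishing strongly regular orbital integrals. Then $f$ is killed by all invariant distributions on $X$ (by all those fixed by $w$, if $X=G$).
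\end{theorem}

The usual proof of such a statement descends to the centralizer of the semisimple part of an element, which over $\FF$ need not be rational. We replace it by the idea of Mezer \cite{Me}. One descends along a Frobenius power $x\mapsto x^{p^k}$, until only purely inseparable elements are left. On these the coefficients of the characteristic polynomial are so constrained that a one-parameter family of automorphisms finishes the argument. In \cite{Me} the descent is made on one fiber of the characteristic polynomial, and the automorphisms are rank one perturbations. Here it is made on a neighborhood of the fiber (section \ref{descent}), and the automorphisms are central translations of the Fourier transform (section \ref{vanishing}).

In section \ref{level} we deduce the bounds on level and depth. The packets are constructed in section \ref{packets}, and the identities are proved in section \ref{identities}. Appendix \ref{close} sets up the approximation, and Appendix \ref{zero} lists what we use over characteristic zero. We take \cite{Ar} and \cite{Mok} as published, so Theorem \ref{precise} inherits their dependence on the twisted weighted fundamental lemma (see \cite{AGIKMS} and \cite{HD} on this point). Theorem \ref{main} does not depend on them.

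\subsection{Attributions}
Close fields are due to Deligne \cite{De} and Kazhdan \cite{Ka2}. The plan of combining them with depth bounds is that of \cite{GV}, and Badulescu \cite{Ba} used them to transport a character identity. Convergence of regular orbital integrals along close fields goes back to Lemaire \cite{Le}, and is used for fundamental lemmas by Bartling and Ito \cite{BI}. The comparison of degrees of homogeneity in section \ref{vanishing} comes from Harish-Chandra's proof of density over characteristic zero \cite{HC}.

\section{Descent to the purely inseparable locus}\label{descent}
\begin{notation}
A \emph{classical algebra} is a finite product $A$ of matrix algebras over finite separable extensions of $\FF$, with an $\FF$-linear anti-involution $*$ and a central element $c$ such that $c+c^*=1$. Put $U(A)=\{a: a^*a=1\}$ and $\fu(A)=\{a:a+a^*=0\}$. We consider three kinds of spaces $X$ with an action of a group $\Gamma$, and with a map $y:X\to A$ which takes this action to conjugation.
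\begin{itemize}
\item[(L)] $X=\fu(A)$, $\Gamma=U(A)$ and $y(x)=x$.
\item[(U)] $X=U(A)$, $\Gamma=U(A)$ and $y(x)=x$.
\item[(T)] $A=M_N(\EE)$ and $X=\Gamma=A^\times$. The action is $\gamma.x=\gamma x\gamma^\dagger$, where $\dagger$ is the conjugate transpose, and $y(x)=x(x^\dagger)^{-1}$.
\end{itemize}
The space (T) is $\tG$. For it, the anti-automorphism $a\mapsto xa^\dagger x^{-1}$ inverts $y(x)$, and its square is conjugation by $y(x)$. Determinants and characteristic polynomials refer to left multiplication on the $\FF$-space $A$. Write $\ch(x)$ for the characteristic polynomial of $y(x)$.
\end{notation}

\begin{definition}
Let $I(X)$ be the space of $\Gamma$-coinvariants of $\Sc(X)$, and let $[f]$ be the class of $f$. Let $Z(f)$ be the set of $x\in X$ such that $[f1_W]\neq0$ for every invariant open and closed set $W$ containing $x$.
\end{definition}
The set $Z(f)$ is closed and invariant, and depends only on $[f]$. The next lemma is a form of the localization principle \cite[\S1.4]{Ber}.
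\begin{lemma}\label{local}
\begin{enumerate}
\item If $m$ is an invariant locally constant function vanishing on $Z(f)$, then $[mf]=0$. In particular $[f]=0$ if $Z(f)$ is empty.
\item If $f$ restricts to $0$ in $I(\ch^{-1}(P))$, then $Z(f)$ does not meet $\ch^{-1}(P)$. In particular $\ch$ is bounded on $Z(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), cover $\supp f$ by finitely many disjoint invariant open and closed sets $W$, on each of which $m$ is constant and either $m=0$ or $[f1_W]=0$. For (2), we can change $f$ within its class so that it vanishes on the fiber. Then a compact open neighborhood of $P$ misses the compact set $\ch(\supp f)$.
\end{proof}

\begin{theorem}\label{thin}
If $Z(f)$ is nowhere dense, then $[f]=0$.
\end{theorem}
This implies Theorem \ref{main}. Indeed, $G$ is open and closed in the full isometry group, which is of type (U), and $GL_a(\EE)$ is of type (U) with $A=M_a(\EE)^2$. For $x$ in a dense open set, the fiber of $\ch$ through $x$ is a finite union of closed strongly regular orbits. If $f$ is as in Theorem \ref{main}, then $Z(f)$ misses these fibers by Lemma \ref{local}.

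The proof of Theorem \ref{thin} takes this section and the next. We first extend the Frobenius power from a fiber of $\ch$ to a neighborhood, in such a way that it keeps satisfying one separable equation.

\begin{lemma}\label{frob}
Let $x_0\in X$, and let $q\geq\dim A$ be a power of $p$. There are a separable polynomial $Q\in\FF[T]$, a compact open neighborhood $V$ of $\ch(x_0)$, and polynomials $r_P$ depending continuously on $P\in V$, with the following properties. The map $e(x):=r_{\ch(x)}(y(x))$ on $\ch^{-1}(V)$ satisfies $e(x_0)=y(x_0)^q$ and $Q(e(x))=0$. In the three cases we have respectively
$$e(x)^*=-e(x),\qquad e(x)^*=e(x)^{-1},\qquad xe(x)^\dagger x^{-1}=e(x)^{-1}.$$
\end{lemma}
\begin{proof}
Let $P_0=\ch(x_0)$. Multiplication by $T^q$ on $\FF[T]/P_0$ is diagonalizable over $\overline\FF$, so its minimal polynomial $Q$ is separable and $Q'(T^q)$ is a unit. Identify all the algebras $\FF[T]/P$ with the space of polynomials of degree less than $\dim A$. By the implicit function theorem, for $P$ near $P_0$ there is a unique root $r_P\in\FF[T]/P$ of $Q$ near $T^q$, and it is continuous in $P$.

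Let $\tau(T)=-T$ in case (L), and $\tau(T)=T^{-1}$ otherwise. For $P$ in the image of $\ch$, this substitution is an automorphism of $\FF[T]/P$. Taking $P=P_0$ shows that $\tau$ permutes the roots of $Q$. So $r_P(\tau(T))$ and $\tau(r_P(T))$ are both roots of $Q$ near $\tau(T)^q$. They are equal once $V$ is small, which gives the last assertion.
\end{proof}

\begin{proposition}\label{slice}
Suppose that $Z(f)$ is nowhere dense and contains $x_0$. Then there are a classical algebra $A'$ and $f'\in\Sc(\fu(A'))$ such that $Z(f')$ is nowhere dense and non-empty. In case (L) one can take for $A'$ the centralizer of $x_0^q$, with $q$ as in Lemma \ref{frob}.
\end{proposition}
\begin{proof}
We will find an invariant open and closed set $W\ni x_0$ and a continuous equivariant map $\beta:W\to\Sigma$ such that:
\begin{itemize}
\item the orbits in $\Sigma$ are open, and the stabilizer of $\beta(x_0)$ is $U(A')$;
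\item the fiber $W'$ through $x_0$ is equivariantly homeomorphic to an open and closed subset of $\fu(A')$.
\end{itemize}
Then $\Gamma W'=\Gamma\times^{U(A')}W'$ is open and closed in $X$. Both groups are unimodular, so Frobenius descent \cite[\S1.5]{Ber} gives $I(\Gamma W')\cong I(W')$, compatibly with multiplication by invariant locally constant functions. If $f'$ represents the image of $f|_{\Gamma W'}$, then $Z(f')=Z(f)\cap W'$, and we are done.

We use two remarks. First, let $\epsilon\in A$ be a root of the separable polynomial $Q$. Its centralizer $A'$ is a product of matrix algebras over separable extensions. A root of $Q$ near $\epsilon$ is conjugate to $\epsilon$ by an element near $1$, and it equals $\epsilon$ if it commutes with $\epsilon$. Second, in a classical algebra every $a=a^*$ near $1$ is $b^*b$ for some $b$ near $1$. Indeed $b\mapsto b^*b$ is a submersion at $1$, because $a=ca+(ca)^*$.

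\begin{case} $X$ is of type (L). \end{case}
Take $W=\ch^{-1}(V)$, $\beta=e$ and $\Sigma=\{\epsilon\in X:Q(\epsilon)=0\}$. If $\epsilon$ and $a\epsilon a^{-1}$ lie in $\Sigma$ and $a$ is near $1$, then $a^*a$ lies in the centralizer $A'$ of $\epsilon$. So $a^*a=b^*b$ with $b\in A'$, and $ab^{-1}\in U(A)$. Thus the orbits are open. The fiber over $\epsilon=e(x_0)$ lies in $W\cap\fu(A')$. On this set $e(x)$ commutes with $\epsilon$, so the condition $e(x)=\epsilon$ is open and closed.

\begin{case} $X$ is of type (U). \end{case}
Here and in the next case we arrange that $|\det(e(x)+y(x))|$ is a non-zero constant on $W$. If $p$ is odd, choose $q$ so that $\lambda^q=\lambda$ for those eigenvalues $\lambda$ of $y(x_0)$ which are roots of unity. Then $\lambda^q+\lambda\neq0$ for all the eigenvalues, and it is enough to shrink $V$. If $p=2$, the involution is non-trivial on every stable factor of the center of $A$, so each such factor has infinitely many elements of norm $1$. We then replace $e$ by a central constant of norm $1$ for which $e+y(x_0)$ is invertible, and define $W$ by the condition on the determinant.

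Take $\beta=e$. As in Case 1, $W'$ is open and closed in $U(A')$, and $\epsilon=e(x_0)$ is a central element of $A'$ with $\epsilon^*\epsilon=1$. Put $a=x(\epsilon+x)^{-1}$. Then $a+a^*=1$ and $x=\epsilon a(a^*)^{-1}$. Hence $x\mapsto Y=a-c$ is a homeomorphism from a level set of $|\det(\epsilon+x)|$ in $U(A')$ onto a non-zero level set of $|\det(c+Y)|$ in $\fu(A')$. The latter is open and closed.

\begin{case} $X$ is of type (T). \end{case}
With $e$ and $W$ chosen as in Case 2, put
$$\beta(x)=x+e(x)x^\dagger=\big(1+e(x)y(x)^{-1}\big)x.$$
This is invertible, and $\beta(x)^\dagger=x^\dagger+e(x)^{-1}x$, so $y(\beta(x))=e(x)$. Take $\Sigma=\{h\in X:Q(y(h))=0\}$ if $p$ is odd, and $\Sigma=\{h:y(h)=e\}$ if $p=2$.

Let $h\in\Sigma$ and $\epsilon=y(h)$. The centralizer $A'$ of $\epsilon$ is a classical algebra for $a^*=ha^\dagger h^{-1}$, and the stabilizer of $h$ is $U(A')$. A nearby $h'\in\Sigma$ can be moved slightly so that $y(h')=\epsilon$. Then $h'=ah$ with $a=a^*\in A'$ near $1$. Writing $a=bb^*$ gives $h'=b.h$, so the orbits are open.

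Now let $h=\beta(x_0)$. For invertible $a\in A'$, the point $x=ah$ satisfies
$$x+\epsilon x^\dagger=(a+a^*)h,\qquad y(x)=\epsilon a(a^*)^{-1}\in A'.$$
Every $x\in W'$ has this form, with $a=y(x)(\epsilon+y(x))^{-1}$, and $|\det a|$ is constant on $W'$. So $x\mapsto a-c$ identifies $W'$ with the part of a level set of $|\det(c+Y)|$ in $\fu(A')$ on which $x\in W$ and $e(x)=\epsilon$. As before, these conditions are open and closed.
\end{proof}

By Proposition \ref{slice} it is enough to prove Theorem \ref{thin} in case (L), and we do so by induction on $\dim A$. If $A$ is commutative then the action is trivial, $Z(f)=\supp f$ is open, and there is nothing to prove. In general let $\cP$ be the \emph{purely inseparable locus}, that is, the set of $Y\in\fu(A)$ such that $Y^{p^k}$ is central for some $k$. Proposition \ref{slice} and the induction hypothesis give:
\begin{corollary}\label{insep}
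If $f\in\Sc(\fu(A))$ and $Z(f)$ is nowhere dense, then $Z(f)\subset\cP$.
\end{corollary}

\section{Vanishing on the purely inseparable locus}\label{vanishing}
Together with Corollary \ref{insep}, the following theorem completes the proof of Theorems \ref{thin} and \ref{main}.
\begin{theorem}
Let $A$ be non-commutative, and let $f\in\Sc(\fu(A))$ satisfy $Z(f)\subset\cP$. Then $[f]=0$.
\end{theorem}
\begin{proof}
Let $\tr$ be the matrix trace, with values in the center of $A$, and let $Z_0$ be the $*$-fixed part of the center. The invariant form $B(Y,Y')=\operatorname{Tr}_{Z_0/\FF}\tr(YY')$ on $\fu(A)$ is non-degenerate. Indeed, over $\overline\FF$ it is a sum of trace forms of algebras $\mathfrak{gl}$ and, for odd $p$, $\mathfrak{so}$ and $\mathfrak{sp}$. The Fourier transform $f\mapsto\hat f$ defined by $\psi_\FF\circ B$ acts bijectively on coinvariants.

Choose a non-commutative minimal $*$-stable factor $A_1$ of $A$. It consists of matrices of some size $l\geq2$ over its center.

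\begin{case} The involution is non-trivial on the center of $A_1$, and $p$ divides $l$. \end{case}
Choose a non-zero $z\in\fu(A_1)$ which is central in $A$. Over $\overline\FF$, an element of $\cP$ has a single eigenvalue in each matrix factor. So the trace of its component in $A_1$ is zero, and $B(z,\cdot)$ vanishes on $\cP$. By Lemma \ref{local},
$$[\psi_\FF(\mu B(z,\cdot))f]=[f]\qquad\text{for all }\mu\in\FF.$$
Hence $[\hat f]$, and with it $Z(\hat f)$, is preserved by all the automorphisms $Y\mapsto Y+\mu z$. But $\ch(Y+\mu z)$ is unbounded in $\mu$, whereas $\ch$ is bounded on $Z(\hat f)$. So $Z(\hat f)$ is empty, and $[f]=0$.

\begin{case} The involution is trivial on the center of $A_1$, or $p$ does not divide $l$. \end{case}
Let $\fs\neq0$ be the trace zero part of $\fu(A_1)$, let $d=\dim_\FF\fs$, and let $\cN\subset\fs$ be the set of nilpotent elements. We have an orthogonal decomposition $\fu(A)=\fs\oplus\fr$, in which $U(A_1)$ acts only on $\fs$ and the other factors of $U(A)$ act only on $\fr$. So $I(\fu(A))=I(\fs)\otimes I(\fr)$.

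We also have $\cP\subset\cN\times\fr$. In the first alternative this is because $p$ is odd and a central skew element is zero. In the second it is because the single eigenvalue of an element of $\cP\cap\fs$ is $\tr/l=0$.

Let $I_0=\{[u]\in I(\fs):Z(u)\subset\cN\}$. By Lemma \ref{local}, this is the common kernel of the multiplications by $1-1_V\circ\ch$, for $V$ a compact open neighborhood of $\ch(0)$. Therefore $[f]\in I_0\otimes I(\fr)$, and it remains to show that $I_0=0$. By the same lemma, $I_0$ injects into $I(\cN)$.

There are finitely many orbits $\mathcal O$ in $\cN$, since they are classified by a partition and by forms on the multiplicity spaces (see also \cite{McN}). The stabilizer of $Y\in\cN$ is the unitary group of the centralizer of $Y$ in $A_1$, and it is smooth because $b\mapsto b^*b$ is a submersion. So the tangent space of its orbit is $[\fs,Y]$, and $B(Y,[\cdot,\cdot])$ makes the orbit a symplectic manifold. Its dimension is less than $d$, because $\operatorname{ad}Y$ has a kernel on $\fs$.

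Choose $t\in\FF^\times$ with $|t|\neq1$ which preserves every orbit in $\cN$, and put $\delta u(Y)=u(t^{-1}Y)$. Integration against the symplectic measure shows that $\delta$ acts on the line $I(\mathcal O)$ by $|t|^{\dim\mathcal O/2}$. The space $I(\cN)$ has a finite filtration whose graded pieces are quotients of these lines. So $I_0$ is finite dimensional, and each eigenvalue of $\delta$ on it is $|t|^a$ with $a<d/2$.

Suppose that $[u]\in I_0$ is an eigenvector, with eigenvalue $|t|^a$. Then $[\hat u]$ is an eigenvector in $I(\fs)$, with eigenvalue $|t|^{d-a}$. The set $Z(\hat u)$ is preserved by $t^{\mathbb Z}$ and $\ch$ is bounded on it, so it lies in $\cN$. Thus $[\hat u]\in I_0$, and $d-a<d/2$. This contradicts $a<d/2$.
\end{proof}

\section{Bounds on level and depth}\label{level}
From here on we use both appendices.
\begin{notation}
The fields $\FF_i$ of Appendix \ref{close} have characteristic zero and approximate $\FF$. A function $f$ or a parameter $\psi$ over $\FF$ has lifts $f_i$, $\psi_i$ over $\FF_i$. Statements about $i$ are meant for almost all $i$ with respect to a fixed ultrafilter. The letter $K$ denotes a principal congruence subgroup, and $\iota_i$ is the isomorphism between the Hecke algebras of $K$ and $K_i$.

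A parameter has \emph{depth at most $m$} if it is trivial on the ramification subgroups of index greater than $m$. A sequence of parameters over the $\FF_i$ is \emph{bounded} if its depth is at most some fixed $m$. A sequence of irreducible representations is \emph{bounded} if it has $K_i$-fixed vectors for some fixed $K$. The characters of an unbounded sequence vanish on $f_i$, for every $f$.
\end{notation}
There are finitely many discrete parameters of depth at most $m$. There are also finitely many discrete series representations of $G$ with $K$-fixed vectors, and $\iota_i$ preserves the discrete series. So a bounded sequence of either kind is the lift of a single object over $\FF$.

\begin{lemma}\label{elliptic}
Let $\Theta$ be either $\tTh_\phi$ with $\phi$ discrete, or a non-empty finite sum of distributions $\Theta_\pi$ with $\pi$ in the discrete series of $G$. Then there is a non-empty open set $U$ of elliptic strongly regular elements such that $\Theta(1_{U'})\neq0$ for every non-empty compact open $U'\subset U$.
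\end{lemma}
\begin{proof}
Choose $K$ such that the representations involved have $K$-fixed vectors, and an index $j$ for which $\iota_j$ is defined. Take pseudo-coefficients of the corresponding representations over $\FF_j$ (Theorem \ref{pseudo}). By Lemma \ref{project} we may take them bi-invariant under $K_j$. The isomorphisms $\iota_i$ preserve temperedness and commute with $\theta$ and $w$. So $\iota_j^{-1}$ gives functions over $\FF$ whose lifts are pseudo-coefficients. Let $f$ be this function in the twisted case, and the corresponding symmetrized sum in the other case.

We have $\Theta(f)\neq0$. By Theorem \ref{main}, $O(x,f)$ is a non-zero constant for $x$ in some non-empty compact open set $U$ of strongly regular elements. By Lemma \ref{regular}, $O(\cdot,f_i)$ is equal to the same constant on $U_i$. By Theorem \ref{pseudo}, $U_i$ consists of elliptic elements, and hence so does $U$. By the same theorem, the character $\Theta_i$ which lifts $\Theta$ is non-zero and has constant argument on $U_i$. Thus $\Theta(1_{U'})=\Theta_i(1_{U'_i})\neq0$.
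\end{proof}

\begin{theorem}\label{bounded}
Let $\varphi_i$ be discrete parameters of $G$ over $\FF_i$, and let $\pi_i$ be a member of the packet of $\varphi_i$. Then $(\pi_i)$ is bounded if and only if $(\varphi_i)$ is bounded.
\end{theorem}
\begin{proof}
The map from strongly regular elements to their conjugacy classes is a submersion. So every locally constant compactly supported function of a strongly regular class is the orbital integral of a test function supported on the same classes. We use this in both directions.

\begin{case} $(\pi_i)$ is bounded. \end{case}
The packets have at most $2^N$ members, so we can arrange these in finitely many sequences. The bounded ones lift discrete series representations of $G$. Let $\Theta$ be the sum of the distributions $\Theta_\pi$ of these representations. Then $S_{\varphi_i}(u_i)=\Theta(u)$ for all $u\in\Sc(G)$. Take $U$ as in Lemma \ref{elliptic}, and a strongly $\tG$-regular $y\in U$.

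By Hilbert's Theorem 90 in the \'etale algebra generated by $y$, this element is a norm of some $x\in\tG$. The norm is a homeomorphism from the conjugacy classes near $x$ to the stable classes near $y$. The norms of $x$ make up the stable classes of $y$ and $w(y)$. Moreover $\Delta(y,x)=\Delta(w(y),x)$, since this holds over $\FF_i$. So for a small compact open $U'\ni y$, the function $u=1_{U'}+1_{w(U')}$ is a transfer of a function $f$ supported near $x$. By Lemma \ref{matching}, $u_i$ is a transfer of $f_i$, and
$$\tTh_{\varphi_i}(f_i)=S_{\varphi_i}(u_i)=2\Theta(1_{U'})\neq0.$$
Therefore $(\Pi_{\varphi_i})$ is bounded, and so is $(\varphi_i)$ by Theorem \ref{GLN}.

\begin{case} $(\varphi_i)$ is bounded. \end{case}
Then $\varphi_i=\phi_i$ for a discrete parameter $\phi$ over $\FF$. By Lemma \ref{elliptic} there is $f\in\Sc(\tG)$, supported on elliptic strongly regular elements, with $\tTh_\phi(f)\neq0$. It has a symmetric transfer $u\in\Sc(G)$ supported on elliptic strongly $\tG$-regular elements. We can choose $u$ so that its orbital integrals are constant on each stable class.

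Let $H\neq G$ be an elliptic endoscopic group. The sum of $\Delta(y,\cdot)$ over the conjugacy classes in an elliptic stable class of $G$ is zero, being a multiple of the sum of a non-trivial character of a finite group. So $0$ is a transfer of $u$ to $H$. By Lemma \ref{matching}, $u_i$ is a transfer of $f_i$, and $0$ is a transfer of $u_i$ to $H$. Hence $\Theta_{\phi_i,s}(u_i)=0$ for all $s\neq1$ in $\cS_\phi$. Fourier inversion on $\cS_\phi$ and Lemma \ref{twisted} give
$$\Theta_{\pi_i}(u_i)=|\cS_\phi|^{-1}S_{\phi_i}(u_i)=|\cS_\phi|^{-1}\tTh_\phi(f)\neq0.$$
So $(\pi_i)$ is bounded.
\end{proof}

\begin{corollary}\label{uniform}
For each $K$ there is $m$ such that, for almost all $i$, every irreducible representation of $G(\FF_i)$ with $K_i$-fixed vectors has a Langlands parameter of depth at most $m$. For each $m$ there is $K$ for which the converse holds.
\end{corollary}
\begin{proof}
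For the discrete series, apply Theorem \ref{bounded} to the finitely many representations or parameters involved. By the Langlands classification and \eqref{induced}, any irreducible representation embeds in some $\Ind_P^G\sigma$ with the same parameter, where $\sigma$ is a product of essentially discrete series of general linear groups and a discrete series of a classical group. By Jacquet's lemma and the Iwasawa decomposition, it has $K_i$-fixed vectors exactly when $\sigma$ has vectors fixed by the Levi part of $K_i$. The general linear factors are covered by Theorem \ref{GLN}.
\end{proof}

\section{Construction of the packets}\label{packets}
\begin{proposition}\label{define}
For each parameter $\psi$ over $\FF$ and each character $\rho$ of $\cS_\psi=\cS_{\psi_i}$, the sequence $\pi(\psi_i,\rho)$ lifts a finite sum of irreducible unitary representations of $G$.
\end{proposition}
\begin{proof}
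First let $\pi_i$ be irreducible representations whose Langlands parameters lift a fixed one. Embed $\pi_i$ in $\Ind\sigma_i$ as in the last proof. By Theorems \ref{bounded} and \ref{GLN}, $(\sigma_i)$ lifts a representation $\sigma$. For small $K$ the module $\pi_i^{K_i}$ is non-zero, and by Lemma \ref{ind} it corresponds to a simple submodule of $(\Ind\sigma)^K$. There are finitely many possibilities up to isomorphism, so $(\pi_i)$ lifts an irreducible $\pi$. If the $\pi_i$ are unitary, then $\tr\pi(f^**f)=\tr\pi_i(f_i^**f_i)\geq0$ for all $f$, and so $\pi$ is unitary.

Only finitely many Langlands parameters have the infinitesimal parameter of $\psi$. By Theorem \ref{moeglin}, $\pi(\psi_i,\rho)$ is therefore a finite sum of sequences of the kind just considered.
\end{proof}

\begin{definition}
Let $\pi(\psi,\rho)$ be the sum given by Proposition \ref{define}. Thus
\begin{equation}\label{limit}
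\Theta_{\psi,s}(f)=\Theta_{\psi_i,s}(f_i)\qquad\text{for each }f\in\Sc(G).
\end{equation}
\end{definition}

\begin{proof}[Proof of Theorem \ref{precise}(3)]
Lifting preserves and reflects irreducibility, temperedness, discreteness and isomorphism. So the map is injective and has tempered irreducible values, which are discrete exactly for discrete $\phi$. Formula \eqref{induced} follows from the same formula over $\FF_i$ and Lemma \ref{ind}.

Let $\pi$ be in the discrete series, with lift $\pi_i=\pi(\varphi_i,\rho_i)$. By Theorem \ref{bounded}, $(\varphi_i,\rho_i)$ lifts a pair $(\phi,\rho)$, and then $\pi=\pi(\phi,\rho)$. Every other irreducible tempered representation is a summand of the left side of \eqref{induced} with $\phi^-$ discrete. So the map is onto.
\end{proof}

In \eqref{limit} the exceptional set of indices depends on $\psi$ and $f$. We will need to remove this dependence for tempered parameters.
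\begin{proposition}\label{family}
Fix $m$ and $K$. For almost all $i$, we have $\Theta_{\phi_i,s}\circ\iota_i=\Theta_{\phi,s}$ on the Hecke algebra of $K$, simultaneously for all tempered $\phi$ of depth at most $m$ and all $s$.
\end{proposition}
\begin{proof}
Write $\phi=\tau\oplus\phi^-\oplus\tau^*$, where $\phi^-$ collects the irreducible summands which are conjugate self-dual of the same sign as $\phi$. Then $\cS_\phi=\cS_{\phi^-}$, and \eqref{induced} reads $\pi(\phi,\rho)=\Ind(\Pi_\tau\otimes\pi(\phi^-,\rho))$. There are finitely many possible $\phi^-$. The irreducible summands of $\tau$ are unramified twists of members of a finite set. So the claim follows from finitely many applications of Lemma \ref{ind}.
\end{proof}

\section{Stability and the character identities}\label{identities}
\begin{theorem}\label{stable}
The distributions $S_\psi$ are stable.
\end{theorem}
\begin{proof}
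We argue by induction on the rank. Let $f$ have vanishing stable orbital integrals. We may assume that $f$ is symmetric.

Let $\phi$ be tempered and not discrete. By \eqref{induced}, $S_\phi(f)=(\Theta_{\Pi_\tau}\otimes S_{\phi^-})(f^P)$, where $f^P$ is the constant term of $f$ on a proper Levi subgroup $GL_a(\EE)\times G^-$. By parabolic descent, $f^P$ has vanishing stable orbital integrals. By the induction hypothesis, applying $S_{\phi^-}$ in the second variable gives a function on $GL_a(\EE)$ with vanishing strongly regular orbital integrals. So $S_\phi(f)=0$ by Theorem \ref{main}.

Now let $\phi$ be discrete. Let $f_\phi$ be the symmetrized sum of pseudo-coefficients which the proof of Lemma \ref{elliptic} attaches to $\Theta=S_\phi$. Then $S_\phi(f_\phi)>0$, and $S_{\phi'}(f_\phi)=0$ for all other tempered $\phi'$. By Theorem \ref{pseudo} and the stability of $S_{\phi_i}$, the orbital integrals of $(f_\phi)_i$ are constant on stable classes. By Lemma \ref{regular}, so are those of $f_\phi$. Form the finite sum
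$$f'=\sum_{\phi\text{ discrete}}\frac{S_\phi(f)}{S_\phi(f_\phi)}\,f_\phi .$$
Every tempered $S_\phi$ kills $f-f'$. By Corollary \ref{uniform} and Proposition \ref{family}, the same is true of $f_i-f'_i$ over $\FF_i$. By Corollary \ref{spectral} the stable orbital integrals of $f_i-f_i'$ vanish, and by Lemma \ref{matching} so do those of $f-f'$.

Thus $f'$ has vanishing stable orbital integrals. Its orbital integrals are constant on stable classes, so they vanish too. Theorem \ref{main} gives $S_\phi(f')=0$ for all $\phi$, which means that all the coefficients in $f'$ are zero. We conclude that $f_i$ has vanishing stable orbital integrals, and $S_\psi(f)=S_{\psi_i}(f_i)=0$ for every $\psi$.
\end{proof}

\begin{notation}
Let $(X,H)$ be an endoscopic pair and $\eta$ a parameter of $H$. Write $S_\eta$ for the stable distribution on $H$ attached to $\eta$, and $T_\eta$ for the distribution $\tTh_\eta$ or $\Theta_{\psi,s}$ on $X$. The identities in Theorem \ref{precise}(2) then read $T_\eta(f)=S_\eta(f^H)$.
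\end{notation}

\begin{theorem}\label{transfer}
For every symmetric $f\in\Sc(X)$ there is a symmetric $u\in\Sc(H)$ such that $u_i$ is a transfer of $f_i$. If $X=\tG$, then every symmetric $u$ occurs for some $f$.
\end{theorem}
\begin{proof}
We apply Corollary \ref{uniform} (and Theorem \ref{GLN}) three times. Choose $m$ such that $T_\eta(f_i)=0$ for all tempered $\eta$ over $\FF_i$ of depth greater than $m$. Choose $K'\subset H$ such that all irreducible representations of $H(\FF_i)$ with parameter of depth at most $m$ have $K'_i$-fixed vectors. Choose $m'\geq m$ such that all those with $K'_i$-fixed vectors have parameter of depth at most $m'$.

Let $J$ be a set in the ultrafilter on which these statements hold, on which $f_i=\iota_if$, and on which Proposition \ref{family} and Lemma \ref{twisted} hold for depth $m'$ at the level of $f$ and at the level $K'$. Fix $j\in J$, and take a symmetric transfer $v$ of $f_j$.

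By Theorem \ref{moeglin}, the representations of $H(\FF_j)$ with parameter of depth at most $m$ form a union of Bernstein components. Projecting $v$ to this union changes none of the values $S_\eta(v)=T_\eta(f_j)$ with $\eta$ tempered. So by Lemma \ref{project} there is a symmetric $K'_j$-bi-invariant $v'$ with the same values. Put $u=\iota_j^{-1}v'$. For $i\in J$ and tempered $\eta$ over $\FF$ of depth at most $m'$,
$$S_{\eta_i}(\iota_iu)=S_{\eta_j}(v')=T_{\eta_j}(f_j)=T_{\eta_i}(f_i).$$
For tempered parameters over $\FF_i$ of larger depth, both ends vanish. By Corollary \ref{spectral}, $\iota_iu$ is a transfer of $f_i$, and $\iota_iu=u_i$ for almost all $i$.

For the second assertion exchange the roles of $X$ and $H$. Start from $u$, take a function on $\tG(\FF_j)$ with transfer $u_j$, and project it to the representations of depth at most $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}(1) and (2)]
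Part (1) follows from Theorem \ref{transfer} and Lemma \ref{matching}. Let $f$ and $u$ be as in Theorem \ref{transfer}, and let $\eta$ be any parameter of $H$. By \eqref{limit} and Lemma \ref{twisted},
$$T_\eta(f)=T_{\eta_i}(f_i)=S_{\eta_i}(u_i)=S_\eta(u).$$
By Theorem \ref{stable}, applied to each factor of $H$, we may replace $u$ by any other transfer. This proves (a) and (b).

It remains to prove uniqueness. By part (1), property (a) determines $S_\psi$ for all $G$. Each element of $\cS_\psi$ has a representative as in (b), so (b) determines all the $\Theta_{\psi,s}$. Fourier inversion and linear independence of characters then determine $\pi(\psi,\rho)$. In particular the packets do not depend on the approximation.
\end{proof}

\appendix
\section{Approximation by fields of characteristic zero}\label{close}
This appendix puts the method of close fields in the form we need.

Write $\FF=\kappa((t))$. Let $\FF_i$ be obtained from the unramified extension of $\mathbb Q_p$ with residue field $\kappa$ by adjoining $\varpi_i=p^{1/i}$. Then $\mathcal O_{\FF_i}/\varpi_i^i\cong\kappa[t]/t^i$. Fix a non-principal ultrafilter on the indices, and let $R$ be the ring of elements of bounded absolute value in the ultraproduct of the $\FF_i$. It is a henselian valuation ring, and the isomorphisms above identify its residue field with $\FF$. Denote reduction by $a\mapsto\bar a$. We often use the following principle. If every sequence $(x_i)$ has a given property for almost all $i$, then for almost all $i$ every $x_i$ has it. Otherwise one could choose a sequence of counterexamples.

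By Hensel's lemma, finite separable extensions of $\FF$ lift to finite \'etale extensions of $R$, and our groups and pinnings lift to $R$. This defines them over $\FF_i$. Choose additive characters with $\psi_{\FF_i}(a_i)=\psi_\FF(\bar a)$ for $a\in R$. Deligne \cite{De} identifies the Weil groups of $\FF$ and $\FF_i$ modulo their ramification subgroups of index $i$, compatibly with this lifting of extensions, with class field theory and with $\epsilon$-factors. So parameters and endoscopic data lift, and the parameters of depth at most a given $m$ correspond bijectively.

Let $Y$ be a smooth affine $R$-scheme and $f\in\Sc(Y(\FF))$. Then $f$ is described by finitely many congruences. The same congruences define $f_i\in\Sc(Y(\FF_i))$, with $f_i(x_i)=f(\bar x)$ for $x\in Y(R)$, and $f_i(x_i)=0$ for all other sequences. For a nowhere vanishing form $\omega$ of top degree on $Y$,
\begin{equation}\label{integral}
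\int_{Y(\FF_i)}f_i\,|\omega|=\int_{Y(\FF)}f\,|\omega|.
\end{equation}
Indeed, \'etale coordinates and Hensel's lemma reduce this to the volume of a ball.

All our measures come from invariant forms over $R$. On the centralizer of a strongly regular element we use the wedge product of $d\log$ of a basis of characters of its identity component. For unitary groups this is the usual normalization of base change, in which no power of $|2|$ appears.

\begin{lemma}\label{regular}
Let $x\in X(R)$ have strongly regular reduction. Then $O(x_i,f_i)=O(\bar x,f)$. If $y\in H(R)$ is related to $x$, then $\Delta(y_i,x_i)=\Delta(\bar y,\bar x)$.
\end{lemma}
\begin{proof}
The stable class of $x$ is the set of points of a smooth closed $R$-subscheme of $X$. The conjugacy classes in it are distinguished by an invariant in the first cohomology of the centralizer. This is a product of norm residue groups of separable quadratic extensions, and possibly, for odd $p$, the group of square classes. These groups are the same over $\FF$ and $\FF_i$. So an $R$-point of the stable class is conjugate to $x$ over $\FF_i$ exactly when its reduction is conjugate to $\bar x$. Now apply \eqref{integral}.

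The definition of $\Delta$ in \cite[\S3]{LS} and \cite[\S5.3]{KS} requires an admissible embedding of tori, elements conjugating these tori to the standard ones, $a$-data and $\chi$-data. Admissible embeddings exist over $\FF$, as the groups are quasi-split \cite[\S3.2]{Kal}. The first three choices are points of smooth schemes, so they lift to $R$ or to a finite \'etale extension of it, with the $a$-data consisting of units. The $\chi$-data lift by \cite{De}. The factors $\Delta_{II}$ and $\Delta_{IV}$ are values at units of the $\chi$-data and of the absolute value, so they agree over $\FF$ and $\FF_i$. So does the $\epsilon$-factor in the Whittaker normalization.

The factors $\Delta_I$ and $\Delta_{III}$ are values of the pairing of \cite[Appendix A]{KS}, for complexes $T\to T'$ of $R$-tori. One argument is a class in $H^1(R,T\to T')$. The other is a class on the Weil group, given by the same formula over $\FF$ and $\FF_i$. Embed $T$ in an induced torus $T_1$, and replace the complex by the quasi-isomorphic one $T_1\to T_1'=(T_1\times T')/T$. Since $H^1(R,T_1)=0$, the first class comes from a point of $T'_1(R)$. The pairing is the value at this point of the character which the Langlands correspondence for tori attaches to the second class. Embedding $T_1'$ in an induced torus and extending the character, we reduce to class field theory, where the values agree.

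This also shows that over $\FF$ the factor does not depend on the choices.
\end{proof}

\begin{lemma}\label{matching}
Let $f\in\Sc(X)$ and $u\in\Sc(H)$. If $u_i$ is a transfer of $f_i$, then $u$ is a transfer of $f$. The converse holds if $f$ is supported on strongly regular elements and $u$ on strongly $X$-regular ones.
\end{lemma}
\begin{proof}
Let $y\in H(R)$ have strongly $X$-regular reduction. The two sides of the defining identity at $y$ are integrals over smooth closed $R$-subschemes of $H$ and $X$. By Lemma \ref{regular} and \eqref{integral}, each side has the same value at $y_i$ as at $\bar y$. This gives the first assertion.

For the converse, take a sequence $y_i$ at which one of the two sides is non-zero. By the condition on the supports, its stable class is defined over $R$ and has strongly $X$-regular reduction. The reduced class has a rational point because $H$ is quasi-split, and this point lifts. So we may assume that $y\in H(R)$, and apply the first paragraph.
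\end{proof}

Let $L$ be $G$, $GL_N(\EE)$, or a product of such groups. Let $K^0$ be the special maximal compact subgroup which preserves the standard lattice, taken to be a maximal lattice for a classical group. Choose $w$ to preserve this lattice. Let $\Lambda$ be the finitely generated monoid of dominant diagonal matrices built from a uniformizer of $\EE$. We have the Cartan decomposition $L=\bigsqcup_{\lambda\in\Lambda}K^0\lambda K^0$, and the same one over $\FF_i$. A principal congruence subgroup $K$ is normal in $K^0$ and has Iwahori factorizations. Let $e_K$ be its idempotent and $\cH(K)$ its Hecke algebra. The next result is due to Kazhdan \cite{Ka2} and Ganapathy \cite{Ga2}. We recall the argument in order to match it with our lifts.

\begin{proposition}\label{kazhdan}
For almost all $i$ there is an isomorphism $\iota_i:\cH(K)\to\cH(K_i)$, such that $\iota_if=f_i$ for each $f$ and almost all $i$. It commutes with $\theta$ and $w$, and it preserves tempered representations and discrete series.
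\end{proposition}
\begin{proof}
By \eqref{integral}, $(f*f')_i=f_i*f'_i$. The algebra $\cH(K)$ is finitely presented \cite{BD}, so lifting a finite set of generators defines a homomorphism $\iota_i$. Checking on generators, it commutes with $f\mapsto f^*$, with $\theta$ and with $w$. The map $\lambda\mapsto e_K\lambda e_K$ is multiplicative on $\Lambda$, so
$$\iota_i(e_Kk\lambda k'e_K)=e_{K_i}k_i\lambda_ik'_ie_{K_i}$$
for all $\lambda\in\Lambda$ and $k,k'\in K^0/K$ at once. Hence $\iota_i$ is onto and preserves $f\mapsto f(1)$. It is therefore an isometry for the $L^2$ norm, and it matches the double cosets and their volumes. So it preserves the integrability properties of matrix coefficients.
\end{proof}

A sequence $\pi_i$ \emph{lifts} an admissible representation $\pi$ if, for each $K$ and almost all $i$, $\iota_i$ carries $\pi^K$ to $\pi_i^{K_i}$. Then $\tr\pi_i(f_i)=\tr\pi(f)$. The isomorphisms for two levels are compatible for almost all $i$, again by checking on generators. So every irreducible $\pi$ has a unique irreducible lift.

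\begin{lemma}\label{ind}
Let $\sigma_i$ lift a representation $\sigma$ of the Levi factor $M$ of a standard parabolic subgroup $P$, and fix $K$. For almost all $i$, $\iota_i$ carries $(\Ind\sigma\chi)^K$ to $(\Ind\sigma_i\chi)^{K_i}$, simultaneously for all unramified characters $\chi$. If $P$, $\sigma$ and $\chi$ are $\theta$-stable, this is compatible with inducing the action of $\theta$.
\end{lemma}
\begin{proof}
Both spaces are sums of copies of $\sigma^{K\cap M}$, indexed by $(P\cap K^0)\backslash K^0/K$. An element of $\cH(K)$ acts by a matrix with entries in $\cH(K\cap M)$, which does not depend on $\sigma\chi$. It is computed from finitely many Iwasawa decompositions, and these lift to $R$. So the matrices of a finite set of generators correspond. The same applies to $\theta$.
\end{proof}

\begin{theorem}[{see \cite[Theorem 6.1]{ABPS} and \cite{Ga}}]\label{GLN}
For general linear groups, a sequence of irreducible representations is bounded if and only if its sequence of Langlands parameters is. For each $K$ and almost all $i$, the Langlands correspondence takes $\iota_i$ to Deligne's lifting of parameters.
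\end{theorem}

\begin{lemma}\label{twisted}
We have $\tTh_{\psi_i}(f_i)=\tTh_\psi(f)$. For fixed $m$ and $K$ and almost all $i$, we have $\tTh_{\phi_i}\circ\iota_i=\tTh_\phi$ on $\cH(K)\theta$, simultaneously for all tempered $\phi$ of depth at most $m$.
\end{lemma}
\begin{proof}
By Theorem \ref{GLN}, only the sign of the action of $\theta$ is in question. Let $\sigma$ be an irreducible generic $\theta$-stable representation of a $\theta$-stable standard Levi subgroup. Let $a$ be the action of $\theta$ which preserves the Whittaker functional $\ell$, and let $a_i$ be its transport to $\sigma_i$. By the theory of the new vector \cite{JPSS}, there is $K$ such that the Whittaker functional $\ell_i$ is non-zero on $\sigma_i^{K_i}$.

The finite dimensional space $(1-a)\sigma^K$ lies in the kernel of $\ell$. So it is killed by integration against the inverse of the Whittaker character over some compact unipotent subgroup. This relation lifts, and shows that $\ell_i$ kills $(1-a_i)\sigma_i^{K_i}$. Since $\ell_ia_i=\pm\ell_i$, the sign is $+$.

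The normalization of $\Pi_\psi$ is obtained by inducing that of such a $\sigma$ and passing to the Langlands quotient. The tempered $\Pi_\phi$ of depth at most $m$ are induced, together with their normalizations, from $\theta$-fixed unramified twists of finitely many such $\sigma$. Both assertions now follow from Lemma \ref{ind}.
\end{proof}

\section{Results used over characteristic zero}\label{zero}
In this appendix the base field is a finite extension of $\mathbb Q_p$.

\begin{theorem}[{see \cite[Theorems 1.5.1, 2.2.1, \S2.1, \S2.4]{Ar} and \cite[Theorems 2.5.1, 3.2.1, \S3.1, \S3.4]{Mok}}]
Theorem \ref{precise} holds over this field.
\end{theorem}
The existence of transfer in it rests on the work of Waldspurger and Ng\^o. Through the Langlands classification, part (3) attaches a Langlands parameter to every irreducible representation. The \emph{infinitesimal parameter} of $\psi$ is $\gamma\mapsto\psi(\gamma,d_\gamma,d_\gamma)$, where $d_\gamma=\operatorname{diag}(|\gamma|^{1/2},|\gamma|^{-1/2})$, and similarly for Langlands parameters.

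\begin{theorem}[see \cite{Mo1}, \cite{Mo2}, \cite{Mo3} and \cite{Xu}]\label{moeglin}
The restriction of the Langlands parameter to inertia is constant on each Bernstein component. The sum $\bigoplus_\rho\pi(\psi,\rho)$ is multiplicity free, and its members have the infinitesimal parameter of $\psi$.
\end{theorem}

\begin{theorem}[{see \cite{Ka1}, \cite{Ar93} and \cite[\S7]{MW}}]\label{pseudo}
Let $\pi$ be a discrete series representation of $G$, or an extension to $\tG$ of $\Pi_\phi$ with $\phi$ discrete. Then $\pi$ has a pseudo-coefficient, that is, a test function with trace $1$ on $\pi$ and trace $0$ on the other irreducible tempered representations (the other $\theta$-stable ones, for $\tG$).

The orbital integral of any pseudo-coefficient at a strongly regular $x$ vanishes unless $x$ is elliptic. For elliptic $x$ it is a positive multiple of the complex conjugate of the character of $\pi$ at $x$. On $G$, the multiple is the inverse of the volume of the centralizer.
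\end{theorem}

\begin{corollary}\label{spectral}
A symmetric function killed by all tempered $S_\phi$ has vanishing stable orbital integrals. Consequently, for symmetric $f$ and $u$, the function $u$ is a transfer of $f$ as soon as $S_\eta(u)=T_\eta(f)$ for all tempered $\eta$.
\end{corollary}
\begin{proof}
By induction on the rank and parabolic descent, the stable orbital integral is supported on elliptic elements. By the Weyl integration formula, its complex conjugate is orthogonal there to every $S_\phi$. Being stable, it is also orthogonal to every $\Theta_{\phi,s}$ with $s\neq1$. So it is orthogonal to all tempered characters. These span a dense space for the elliptic inner product (\cite{Ka1}, \cite{Ar93}), so it is zero. For the second assertion, subtract from $u$ a symmetric transfer of $f$, and argue in one factor of $H$ at a time.
\end{proof}

By \cite[\S3.9]{BD}, the irreducible representations with $K$-fixed vectors form a union of Bernstein components.
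\begin{lemma}\label{project}
Let $\mathfrak B$ be a union of some of these components, stable under $\theta$ or $w$. For every test function $v$ there is a $K$-bi-invariant $v'$ which has the same traces as $v$ on the irreducible representations in $\mathfrak B$, and trace $0$ on the others. If $v$ is symmetric, $v'$ can be taken symmetric.
\end{lemma}
\begin{proof}
The projection of $v$ to $\mathfrak B$ is a finite sum $\sum a*e_K*b$, because the representations in $\mathfrak B$ are generated by their $K$-fixed vectors. Take $v'=\sum e_K*b*a*e_K$, and average it over $w$ in the symmetric case. For $\tG$ the convolutions are taken in $GL_N(\EE)\rtimes\langle\theta\rangle$.
\end{proof}

\end{document}
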